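# Sampling Planar Ising Ferromagnets Faster than Nested Dissection

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized algorithm that samples the zero-field ferromagnetic Ising model on any planar graph with $m$ edges, to total variation error $\epsilon$, in $m\,2^{O(\sqrt{\log m})}\,\mathrm{polylog}(1/\epsilon)$ time. The couplings may be arbitrary nonnegative numbers, so the bound holds at every temperature, including at criticality. In the same time we compute the partition function to relative error $\epsilon$, and all nearest-neighbor correlations to additive error $\epsilon$. The best previous bound known to us for these tasks is $O(m^{\omega/2})$ arithmetic operations, by nested dissection with fast matrix multiplication.

The sampler follows the strategy of Durfee, Kyng, Peebles, Rao and Sachdeva for random spanning trees: it deletes or contracts one edge at a time, inside a recursion on approximate Schur complements. Our Schur complements are skew-symmetric, so spectral sparsification does not apply to them. We compress them using total positivity. Along the way we prove that every totally nonnegative $k\times k$ matrix with entries at most $1$ can, after preprocessing, be applied to vectors with error $\epsilon$ in $k\,\mathrm{polylog}(k/\epsilon)$ time.

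## 1 Introduction

The planar Ising model is the standard example of an exactly solvable system with a phase transition. Onsager [Ons44] solved it on the square lattice. Kac and Ward [KW52], Kasteleyn [Kas63] and Fisher [Fis66] expressed its partition function as a determinant or a Pfaffian. These formulas give polynomial time algorithms on all planar graphs, which are used in statistical physics and in inference for graphical models [TM09, LMC19].

Given a planar graph $G=(V,E)$ and couplings $\beta_e\ge0$, the task is to draw $\sigma\in\{\pm1\}^V$ with probability proportional to $\exp(\sum_{e=uv}\beta_e\sigma_u\sigma_v)$, or to compute the normalizing constant. We solve both problems, to inverse polynomial error, in $m^{1+o(1)}$ time.

The existing algebraic algorithms run Gaussian elimination along planar separators. A separator of size $\sqrt m$ produces a dense Schur complement, and processing it takes $m^{3/2}$ operations, or $m^{\omega/2}$ with fast matrix multiplication. This bound goes back to Lipton, Rose and Tarjan [LRT79]. With the recently announced bound $\omega\le9/4$ [Ope26], its exponent is $9/8$. We know of no earlier almost-linear time sampler, even for the square lattice at its critical temperature. Our algorithm uses neither separators nor fast matrix multiplication.

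**The Ising Model and Approximate Elimination.** Durfee, Kyng, Peebles, Rao and Sachdeva [DKPRS17] removed a matrix multiplication bottleneck from spanning tree sampling. They decide edges one by one, recursively eliminate everything that is irrelevant to the next group of decisions, and compute each elimination only approximately.

The Ising ferromagnet suits this plan. It is closed under deletion and contraction, and the probability of contracting an edge is determined by a single two-point correlation. The missing ingredient is a fast approximate elimination. The one in [DKPRS17] samples positive semidefinite terms and costs $\epsilon^{-2}$. We give one for planar Ising models whose cost is polylogarithmic in $1/\epsilon$.

### 1.1 Prior Work

Nested dissection evaluates the relevant determinants in $O(m^{\omega/2})$ arithmetic operations [LRT79, AY13]. Wilson [Wil97] used it to sample planar perfect matchings in $O(m^{3/2})$ operations, and Mucha and Sankowski [MS06] reduced this to $O(m^{\omega/2})$. Versions for the Ising model appear in [TM09, LMC19]. These algorithms are exact and allow couplings of either sign. Ours is approximate and requires $\beta_e\ge0$.

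For ferromagnets on general graphs, Jerrum and Sinclair [JS93] approximated the partition function in time polynomial in $m$ and $1/\epsilon$. Randall and Wilson [RW99] derived a sampler by deciding the edges of the random-cluster representation one at a time, as we will. Guo and Jerrum [GJ18] proved polynomial mixing of the random-cluster dynamics. Chen and Zhang [CZ23] obtained nearly linear time with a uniformly nonzero external field. On the critical square lattice, Glauber dynamics mixes in polynomial time [LS12].

The recursion in Section 4 is due to [CDN89, HX16] for exact Schur complements, and to [DKPRS17] for approximate ones. We rely on two published facts about Ising correlations along a face: the Pfaffian formula of Groeneveld, Boel and Kasteleyn [GBK78], and the total nonnegativity theorem of Lis [Lis17].

Compressing Schur complements into low-rank blocks is the idea behind hierarchical matrices and fast direct solvers [Hac99, HY16]. Their rank bounds come from ellipticity and the geometry of a mesh [BH03], and we have neither. We borrow from that area the method of recovering blocks level by level from matrix-vector products [LLY11], and the randomized range finder [HMT11]. Total positivity plays a role here like that of the Monge property in planar shortest paths [FR06]. To our knowledge, the rank bound in Section 6.1 is new.

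## 2 Our Results

### 2.1 Sampling and Counting

We take the input to be the numbers $t_e=\tanh\beta_e\in[0,1]$, written in binary. Time is measured in bit operations on a random access machine.

**Theorem 2.1.** *Let $G$ be a planar graph with $m$ edges and no isolated vertices, let $t\in[0,1]^E$, and let $0<\epsilon\le1/2$. Each of the following can be done in time $m\,2^{O(\sqrt{\log m})}\,\mathrm{polylog}(1/\epsilon)$.*

1. *Output a spin configuration whose law is within total variation distance $\epsilon$ of the Ising measure.*
2. *With probability at least $1-\epsilon$, compute the logarithm of the partition function to additive error $\epsilon$.*
3. *With probability at least $1-\epsilon$, compute $\langle\sigma_u\sigma_v\rangle$ to additive error $\epsilon$ for every edge $uv$.*

We arrange the edges along a curve and call them *rungs*. If an interval of rungs is cut, the cut ends lie on one face. The correlations among these ends form the *state matrix* of the interval, which contains all the information needed to decide its rungs. Restoring half of the rungs is a Schur complement operation, and it gives the state matrix of the other half.

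Theorem 2.1 is proved in Section 4.

### 2.2 Approximating the Schur Complement

State matrices are dense, and we never write them down. We store an *$\eta$-sketch*, which is a product of two sparse matrices within distance $\eta$ of the state matrix. In the next theorem, $N$ is the number of rungs, $B$ is the working precision, and $z$ is the factor by which restoring rungs multiplies the partition function. Section 3 defines these terms precisely.

**Theorem 2.2.** *There are parameters $\Gamma=2^{\Theta(\log^3N)}$ and $\Delta\ge\Gamma$, with $\log\Delta=2^{O(\sqrt{\log N})}$, such that the following holds. Suppose we are given an $\eta$-sketch of the state matrix of an interval $I$, where $|I|$ is a power of two and $2^{-B}\le\eta\le1/\Delta$.*

1. *Given couplings for the left or right half of $I$, the routine* ApproxSchur *returns a $\Gamma\eta$-sketch of the state matrix of the other half.*
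2. *Given couplings for all of $I$, the routine* Close *returns $\ln z$ to additive error $\Delta\eta$.*

*Both take time $|I|\,2^{O(\sqrt{\log N})}B^{O(1)}$ and fail with probability at most $N^{O(1)}2^{-B}$.*

The proof is in Section 5. Every compression multiplies the error, so a long sequence of compressions would destroy all accuracy. We prevent this with one step of iterative refinement at each node of the recursion.

### 2.3 Compressing Totally Nonnegative Matrices

A matrix is *totally nonnegative* if all of its minors are nonnegative. The tool behind Theorem 2.2 applies to every such matrix.

**Theorem 2.3.** *Let $K$ be a totally nonnegative $k\times k$ matrix with entries at most $1$, and let $0<\epsilon\le1/2$. There are matrices $Y,W$ with $\mathrm{polylog}(k/\epsilon)$ nonzeros per row such that $\|K-YW^\top\|\le\epsilon$. With probability at least $1-\epsilon$, they can be found using $\mathrm{polylog}(k/\epsilon)$ products with $K$ and $K^\top$ and $k\,\mathrm{polylog}(k/\epsilon)$ additional time.*

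An individual off-diagonal block of $K$ can have full numerical rank. We show that an upper right block and the opposite lower left block cannot both have large numerical rank. The proof is in Section 6.

## 3 Notation

Logarithms are base $2$, except for $\ln$. We write $\|\cdot\|$ for the Euclidean and operator norms, and $s_r(\cdot)$ for the $r$th largest singular value.

### Ising Models

Since $e^{\beta s}=\cosh\beta\,(1+s\tanh\beta)$ for $s=\pm1$, we work with

$$Z(t)=\sum_\sigma\prod_{e=uv}(1+t_e\sigma_u\sigma_v).$$

This differs from the usual partition function by the factor $\prod_e\cosh\beta_e$. Let $\mu_t$ be the corresponding probability measure and $\langle\cdot\rangle$ its expectation. Write $\sigma_S=\prod_{v\in S}\sigma_v$.

Setting $t_e=0$ deletes $e$, and setting $t_e=1$ contracts it. Expanding the product shows that $Z(t)\ge2^{|V|}$ and $0\le\langle\sigma_S\rangle\le1$. In particular, correlations are continuous on $[0,1]^E$, so the next two facts extend to couplings $0$ and $1$.

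**Fact 3.1** ([GBK78]). *Let $x_1,\dots,x_{2k}$ lie in this cyclic order on a face of a plane graph. Then $\langle\sigma_{x_1}\cdots\sigma_{x_{2k}}\rangle$ is the Pfaffian of the skew-symmetric matrix with entries $\langle\sigma_{x_a}\sigma_{x_b}\rangle$ for $a<b$.*

**Fact 3.2** ([Lis17]). *Let $x_1,\dots,x_k,y_k,\dots,y_1$ lie in this cyclic order on a face of a plane graph. Then the matrix $(\langle\sigma_{x_a}\sigma_{y_b}\rangle)_{a,b}$ is totally nonnegative.*

### Rungs and States

We may add edges of coupling $0$, including parallel edges, without changing the model. We therefore assume that $G$ is connected, and that $N=2m$ is a power of two exceeding both $\log(1/\epsilon)$ and a large constant. This padding does not affect the bound in Theorem 2.1.

Subdivide each edge $e$ by a midpoint, and give the two halves couplings $t_e$ and $1$. Summing out the midpoints recovers the original measure and multiplies $Z$ by $2^m$. The $N$ half-edges are the *rungs*.

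Embed $G$ in the plane, choose a spanning tree, and draw a copy of each tree edge alongside the original. The copies form a tree that meets $G$ only at its vertices. The boundary of a thin neighborhood of this tree is a simple closed curve. It separates the original vertices from the midpoints and crosses every rung exactly once. Number the rungs $1,\dots,N$ along this curve. All of this takes nearly linear time.

Rung $i$ has two *terminals*. The terminal $i^-$ carries the spin of its original vertex, and $i^+$ carries the spin of its midpoint. We order the terminals by

$$1^-\prec2^-\prec\dots\prec N^-\prec N^+\prec\dots\prec2^+\prec1^+ .$$

**Definition 3.3** (State Matrix). Let $I$ be an interval of rungs, and fix couplings for the rungs outside $I$. The *state matrix* $A$ of $I$ is the skew-symmetric matrix, indexed by the terminals of $I$, with $A_{xy}=\langle\sigma_x\sigma_y\rangle$ for $x\prec y$. The expectation is taken in the model with the rungs of $I$ deleted.

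For subintervals $J,R\subseteq I$, we write $A_{JR}$ for the submatrix on their terminals. Note that $A_{JJ}$ is itself a state matrix of $J$, with couplings $0$ on $I\setminus J$.

**Lemma 3.4.** *Let $A$ be a state matrix.*

1. *For every even set $S$ of its terminals, listed in the order $\prec$, we have $\mathrm{Pf}\,A[S]=\langle\sigma_S\rangle$.*
2. *If every terminal in $S_1$ precedes every terminal in $S_2$, then $A[S_1,S_2]$ with its columns reversed is totally nonnegative, with entries in $[0,1]$.*

*Proof.* Take a thin disc around the arc of the curve that crosses the rungs of $I$. Delete the parts of those rungs inside the disc. Make each cut end a pendant vertex, attached with coupling $1$. These vertices carry the terminal spins, and they lie around the disc in the order $\prec$. After adding edges of coupling $0$, the graph is connected and the disc is a face. Now apply Facts 3.1 and 3.2. ∎

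### Schur Complement

To *close* a set $J$ of deleted rungs is to restore them with couplings $t_i$. This multiplies the partition function by

$$z(J)=\Big\langle\prod_{i\in J}(1+t_i\sigma_{i^-}\sigma_{i^+})\Big\rangle .$$

Let $T$ be the skew-symmetric matrix on the terminals of $J$ whose only nonzero entries are $T_{i^-i^+}=t_i$ and $T_{i^+i^-}=-t_i$.

**Lemma 3.5.** *Let $A$ be the state matrix of $I$, let $J$ be a prefix or suffix of $I$, and let $R=I\setminus J$. The matrix*

$$X=(\mathrm{Id}-TA_{JJ})^{-1}T$$

*exists and has entries in $[-1,1]$. After closing $J$, the state matrix of $R$ is*

$$A'=A_{RR}+A_{RJ}\,X\,A_{JR}.\tag{1}$$

We prove this in Section 5.1. It follows that all of the matrices $A$, $A'$ and $X$ have norm at most $2N$.

### Approximation

Fix a precision parameter $B$ with $\log N\le B\le N^2$.

**Definition 3.6** (Oracles and Sketches). An *$\eta$-oracle* for a matrix $A$ is a procedure, not necessarily linear, that maps every vector $x$ to a vector $y$ with $\|y-Ax\|\le\eta\|x\|$. An *$\eta$-sketch* of $A$ is a factored matrix $\hat A=YW^\top$ with $\|\hat A-A\|\le\eta$, where $Y$ and $W$ have $O(B\log^2N)$ nonzeros per row, each of magnitude $N^{O(1)}$.

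A sketch of dimension $k$ gives an oracle with cost $kB^{O(1)}$. Restricting the rows of $Y$ and $W$ gives a sketch of any submatrix.

We often add or compose a constant number of oracles for matrices of norm $N^{O(1)}$. If their errors are at most $\eta\le1$, the result has error $N^{O(1)}\eta$.

Every error parameter below is at least $2^{-B}$. We scale the input of each oracle by a power of two to have norm about $1$, and compute with $O(B)$ bits. Rounding, including truncation of the $t_i$, then contributes at most $2^{-B}$ to each error, which our bounds absorb.

## 4 Algorithm for Sampling Ising Configurations

The sampler rounds each coupling to $0$ or $1$ while preserving the measure on average. This is the random-cluster representation of the Ising model [ES88], generated one edge at a time.

**Lemma 4.1.** *Let $c$ be the correlation between the endpoints of rung $i$ when that rung is deleted. Replace $t_i$ by $1$ with probability*

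$$p=\frac{t_i(1+c)}{1+t_ic},$$

*and by $0$ otherwise. If $t'$ is the resulting vector of couplings, then $\mathbb E\,\mu_{t'}=\mu_t$.*

*Proof.* For $s=\pm1$ we have $1+t_is=(1-t_i)+t_i(1+s)$. Thus the unnormalized measure is a combination of those with $t_i=0$ and $t_i=1$, with coefficients $1-t_i$ and $t_i$. The total masses of these two measures are in the ratio $1:(1+c)$. Normalizing gives the stated probability. ∎

Once all couplings are in $\{0,1\}$, we sample by giving an independent uniform sign to each component formed by the rungs of coupling $1$.

### 4.1 Structure of the Recursion

The number $c$ is an entry of the state matrix of $\{i\}$. We reach these matrices by repeated halving.

> **Algorithm 1: Sample$(I,\hat A)$**
>
> *Input:* an interval $I$ and a sketch $\hat A$ of its state matrix. The couplings $t$ are global.
>
> 1. If $I=\{i\}$, let $c$ be the entry $\hat A_{i^-i^+}$, clipped to $[0,1]$. Round $t_i$ as in Lemma 4.1 and return.
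> 2. Split $I$ into halves $I_1,I_2$.
> 3. Use ApproxSchur on $\hat A$ to close $I_2$ with its current couplings. Call Sample on $I_1$ with the result.
> 4. Use ApproxSchur on $\hat A$ to close $I_1$ with its newly rounded couplings. Call Sample on $I_2$ with the result.

The state matrix of $I$ depends only on couplings outside $I$. These do not change during the call, so $\hat A$ remains valid in step 4.

For the first call, all rungs are deleted. The state matrix then has $A_{xy}=1$ when $x\prec y$ carry the same spin, and $A_{xy}=0$ when they carry different spins. Prefix sums apply this matrix in $O(N)$ additions. Lemma 5.1 below turns this oracle into a $\Gamma2^{-B}$-sketch.

### 4.2 Correctness and Runtime Analysis

*Proof of Theorem 2.1.* Set

$$B=\big\lceil\log\big(\Delta\,\Gamma^{\log N+3}/\epsilon\big)\big\rceil=\log(1/\epsilon)+2^{O(\sqrt{\log N})}.$$

This is at most $N^2$. By Theorem 2.2 and induction, a call at depth $j\le\log N$ receives a sketch with error at most

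$$\Gamma^{j+1}2^{-B}\le\frac{\epsilon}{\Delta\Gamma^2}.$$

So the hypothesis of Theorem 2.2 holds throughout. Each call uses fresh randomness. The probability that any call fails is at most $N^{O(1)}2^{-B}\le\epsilon/2$.

For part 1, couple the algorithm to the process that uses exact values of $c$, using the same uniform random number for each rung. We have $|\partial p/\partial c|\le1$. In the absence of a failure, the two processes therefore first disagree at a given rung with probability $O(\epsilon/\Gamma^2)$. Summed over $N$ rungs, this is at most $\epsilon/2$. The exact process outputs a sample from $\mu_t$ by Lemma 4.1.

For part 2, run Close on the initial sketch. With all rungs deleted, the subdivided graph has partition function $2^{|V|+m}$. Hence the original graph has $Z(t)=2^{|V|}z(\{1,\dots,N\})$. The error in its logarithm is at most $\Delta\Gamma2^{-B}\le\epsilon$.

For part 3, run Algorithm 1 without changing any coupling. The correlation across rung $i$ is $(c+t_i)/(1+t_ic)$, which is $1$-Lipschitz in $c$. For the rung that carries the coupling of an edge $uv$, this equals $\langle\sigma_u\sigma_v\rangle$, since the other half of the edge is contracted.

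Finally, the intervals at each of the $\log N+1$ depths have total length $N$. The running time is therefore $N\,2^{O(\sqrt{\log N})}B^{O(1)}$. ∎

## 5 Schur Complement Approximation

### 5.1 Preliminaries

*Proof of Lemma 3.5.* Assume first that every $t_i$ is positive. Let $M$ be $A$ with $1/t_i$ added at position $(i^-,i^+)$ and subtracted at position $(i^+,i^-)$, for each $i\in J$. Then $M_{JJ}=A_{JJ}-T^{-1}$.

For $F\subseteq J$, write $t^F=\prod_{i\in F}t_i$ and $\sigma_F=\prod_{i\in F}\sigma_{i^-}\sigma_{i^+}$. In Pfaffians, list the terminals of $F$ in consecutive pairs $i^-,i^+$.

Let $J'\subseteq J$. Let $S$ be empty, or a pair of terminals outside $J'$ that do not form a rung of $J$. Expanding in the added entries gives

$$t^{J'}\,\mathrm{Pf}\,M[S,J']=\sum_{F\subseteq J'}t^F\,\mathrm{Pf}\,A[S,F].\tag{2}$$

By Lemma 3.4, $\mathrm{Pf}\,A[S,F]=\pm\langle\sigma_S\sigma_F\rangle$, where the sign is that of the permutation sorting the list into the order $\prec$.

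The pairs of $F$ are nested in the order $\prec$, and unnesting them is an even permutation. Thus the sign is positive when $S$ is empty, and (2) then equals $z(J')$. All terms in this sum are nonnegative, so

$$1\le z(J')\le z(J).$$

In particular $M_{JJ}$ is invertible, and $X=-M_{JJ}^{-1}$.

Next let $S=(x,y)$, where $x\prec y$ are terminals of $R$. If $J$ is a suffix, the terminals of $F$ form one block of even size in the sorted list. If $J$ is a prefix, $x$ and $y$ are adjacent in that list. In both cases the sign is again positive. Therefore

$$\frac{\mathrm{Pf}\,M[x,y,J]}{\mathrm{Pf}\,M[J]}=\frac{\big\langle\sigma_x\sigma_y\prod_{i\in J}(1+t_i\sigma_{i^-}\sigma_{i^+})\big\rangle}{z(J)} .$$

The right side is the correlation after closing $J$. The left side is the $(x,y)$ entry of the Schur complement $A_{RR}-A_{RJ}M_{JJ}^{-1}A_{JR}$. This proves (1).

It remains to bound $X$. For any allowed $S$, the absolute value of (2) is at most

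$$\sum_{F\subseteq J'}t^F\langle\sigma_S\sigma_F\rangle=\Big\langle\sigma_S\prod_{i\in J'}(1+t_i\sigma_{i^-}\sigma_{i^+})\Big\rangle\le z(J').$$

Up to sign, $X_{xy}$ is the Pfaffian of $M_{JJ}$ with $x,y$ removed, divided by $\mathrm{Pf}\,M_{JJ}$. If $x,y$ form rung $i$, this gives

$$|X_{xy}|=t_i\,z(J\setminus\{i\})/z(J)\le1.$$

If they belong to distinct rungs $i,l$, take $S$ to be the other two terminals of those rungs. We get

$$|X_{xy}|\le t_it_l\,z(J\setminus\{i,l\})/z(J)\le1.$$

The diagonal of $X$ is zero. Finally, $\det(\mathrm{Id}-TA_{JJ})=z(J)^2\ge1$, so all the claims extend by continuity to $t_i=0$. ∎

We also need to close an interval in two stages. Let $J$ be a prefix of $I$ and let $R=I\setminus J$. Let $X_I$ and $X_J$ be the matrices of Lemma 3.5 for closing $I$ and $J$ from the state $A$. Let $X'$ be the matrix for closing $R$ from the state $A'$. Then $x=X_Ib$ is given by

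$$x_R=X'\big(b_R+A_{RJ}X_Jb_J\big),\qquad x_J=X_J\big(b_J+A_{JR}x_R\big).\tag{3}$$

For positive couplings, this is block elimination in $(T^{-1}-A)x=b$. The general case follows by continuity.

### 5.2 Approximation of the Schur Complement

ApproxSchur uses two routines. The first turns an oracle into a sketch. We prove its guarantee in Section 6.

**Lemma 5.1.** *There is $\Gamma_0=2^{\Theta(\log^3N)}$ with the following property. Given an $\eta$-oracle for a state matrix of dimension $k$, with $2^{-B}\le\eta\le1/\Gamma_0$, the routine* Compress *returns a $\Gamma_0\eta$-sketch. It makes $B^{O(1)}$ oracle calls, uses $kB^{O(1)}$ additional time, and fails with probability at most $N^{O(1)}2^{-B}$.*

Define

$$\Gamma=\Gamma_0^2,\qquad q=2^{\lceil\sqrt{\log N}\rceil},\qquad\Delta=\Gamma^{q(\lceil\log_qN\rceil+4)}.$$

Since $N$ is large, $\Gamma_0$ exceeds each of the fixed powers of $N$ that occur below.

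The second routine builds an oracle for $X$.

**Lemma 5.2.** *There is an absolute constant $c_0$ with the following property. Let $|I|$ be a power of two, and let $d=\lceil\log_q|I|\rceil$. Suppose we are given couplings on $I$ and an $\eta$-sketch of its state matrix, where*

$$2^{-B}\le\eta\le\Gamma^{-q(d+4)}.$$

*Then* Close *returns an $N^{c_0}\eta$-oracle for $X_I$, and returns $\ln z(I)$ to additive error $2|I|\Gamma^{qd}\eta$. Both the construction and each use of the oracle take time $4^dq|I|B^{O(1)}$. The construction fails with probability at most $N^{O(1)}2^{-B}$.*

*Proof of Theorem 2.2.* Part 2 follows from Lemma 5.2, since $2|I|\Gamma^{qd}\le\Delta$ and $4^dq=2^{O(\sqrt{\log N})}$.

For part 1, let $J$ be the half being closed. Restrict the sketch to $J$ and run Close. Substituting the resulting oracle and the given sketch into (1) gives an $N^{c_0+O(1)}\eta$-oracle for $A'$. By Lemma 3.5, $A'$ is a state matrix. So Compress returns a sketch with error $\Gamma_0N^{c_0+O(1)}\eta\le\Gamma\eta$. The time and failure bounds follow from the two lemmas. ∎

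### 5.3 Properties of Approximate Block Elimination

> **Algorithm 2: Close$(I,\hat A)$**
>
> 1. If $I=\{i\}$, read $c=\hat A_{i^-i^+}$ and clip it to $[0,1]$. Return $\ln(1+t_ic)$ and the oracle $b\mapsto Tb/(1+t_ic)$.
> 2. Split $I$ into $p=\min(q,|I|)$ equal intervals $J_1,\dots,J_p$. Set $\hat A^{(1)}=\hat A$.
> 3. For $s=1,\dots,p$, call Close on the restriction of $\hat A^{(s)}$ to $J_s$. If $s<p$, use (1) and Compress to obtain a sketch $\hat A^{(s+1)}$ on $J_{s+1}\cup\dots\cup J_p$.
> 4. Combine the children's oracles by repeated use of (3). Call the result $\tilde X$.
> 5. Return the sum of the children's estimates of $\ln z$, and the oracle $b\mapsto x_1$ defined by
> $$x_0=\tilde X(b),\qquad\rho=T(b+\hat Ax_0)-x_0,\qquad x_1=x_0+\rho+\tilde X(\hat A\rho).$$

*Proof of Lemma 5.2.* We use induction on $d$. For one rung with true correlation $c$, we have $z=1+t_ic$ and $X=T/(1+t_ic)$. Step 1 therefore meets both error bounds.

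*The children.* Let $A^{(s)}$ be the true state matrix of $J_s\cup\dots\cup J_p$ after closing the earlier blocks. We claim that $\hat A^{(s)}$ has error at most $\eta_s=\Gamma^{s-1}\eta$.

This holds for $s=1$. If it holds for $s$, then $\eta_s\le\Gamma^{-q(d+3)}$, so the induction hypothesis applies to child $s$. Its oracle has error $N^{c_0}\eta_s$. Equation (1) gives an oracle for $A^{(s+1)}$ with error $N^{c_0+O(1)}\eta_s$, and Compress gives a sketch with error at most $\Gamma\eta_s$. This proves the claim.

The factor $z(I)$ is the product of the factors for closing the blocks in order. So the error in $\ln z(I)$ is at most

$$\sum_s2|J_s|\Gamma^{q(d-1)}\eta_s\le2|I|\Gamma^{qd}\eta.$$

*The unrefined oracle.* Let $e_s$ be the error of the oracle that step 4 constructs for closing all of $J_s\cup\dots\cup J_p$. We have $e_p\le\Gamma\eta_p$. Equation (3) uses a constant number of matrices of norm at most $2N$, so

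$$e_s\le\Gamma\max(e_{s+1},\eta_s).$$

Thus $\tilde X$ is a $\zeta$-oracle for $X=X_I$, where $\zeta=\Gamma^{2q}\eta$. The hypothesis on $\eta$ gives $\zeta^2\le\eta$.

*Refinement.* Let $\|b\|=1$ and $x=Xb$, and define the true residual

$$\rho^*=T(b+Ax_0)-x_0=(\mathrm{Id}-TA)(x-x_0).$$

Since $(\mathrm{Id}-TA)^{-1}=\mathrm{Id}+XA$, we have $x=x_0+(\mathrm{Id}+XA)\rho^*$. Consequently

$$x_1-x=(\mathrm{Id}+XA)(\rho-\rho^*)+\big(\tilde X(\hat A\rho)-XA\rho\big).$$

We have $\|\rho-\rho^*\|\le N^{O(1)}\eta$ and $\|\rho\|\le N^{O(1)}\zeta$. The first term therefore has norm at most $N^{O(1)}\eta$. The second has norm at most

$$\zeta\|\hat A\rho\|+\|X\|\,\eta\,\|\rho\|\le N^{O(1)}\zeta^2\le N^{O(1)}\eta.$$

The exponents in this paragraph are absolute constants, independent of $d$ and $c_0$. Choosing $c_0$ larger than them completes the induction.

*Running time.* One use of $\tilde X$ calls each child at most twice, and step 5 uses $\tilde X$ twice. The cost $S(k)$ of one use of the oracle on $k$ rungs thus satisfies

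$$S(k)\le4p\,S(k/p)+qkB^{O(1)}.$$

Hence $S(k)\le4^dqkB^{O(1)}$. The construction cost satisfies

$$C(k)\le p\,C(k/p)+pB^{O(1)}\big(S(k/p)+k\big),$$

which gives a bound of the same form. There are $O(N)$ calls to Compress, and a union bound gives the failure probability. ∎

## 6 Compression of Totally Nonnegative Matrices

In this section, $N$ serves only as a size bound: all input matrices have at most $2N$ rows and columns.

### 6.1 A Crossing Inequality

**Lemma 6.1.** *Let $r\ge2$, and let*

$$K=\begin{pmatrix}P&U\\L&P'\end{pmatrix}$$

*be totally nonnegative, with $r\times r$ blocks and entries at most $1$. Then*

$$\det U\cdot\det L\le2^{-r^2/12}.$$

*Proof.* Every totally nonnegative matrix is a limit of matrices whose minors are all positive [Whi52]. Rescaling the approximants if necessary, we may assume that all minors of $K$ are positive.

Let $f_k(a,b)$ be the logarithm of the minor with rows $a+1,\dots,a+k$ and columns $b+1,\dots,b+k$. Set $f_0=0$. For $k\ge1$, define

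$$\begin{aligned}\varphi_k(a,b)&=f_k(a,b)+f_k(a+1,b+1)-f_k(a,b+1)-f_k(a+1,b),\\ \psi_k(a,b)&=f_k(a,b)+f_k(a+1,b+1)-f_{k+1}(a,b)-f_{k-1}(a+1,b+1).\end{aligned}$$

The Desnanot–Jacobi identity says that $2^{-\varphi_k(a,b)}+2^{-\psi_k(a,b)}=1$. Therefore

$$\varphi_k(a,b)>0,\qquad\psi_k(a,b)>0,\qquad\varphi_k(a,b)+\psi_k(a,b)\ge2.\tag{4}$$

Both quantities telescope. For $a\le a'$ and $b\le b'$,

$$\sum_{a\le u<a'}\ \sum_{b\le v<b'}\varphi_k(u,v)=f_k(a,b)+f_k(a',b')-f_k(a,b')-f_k(a',b).\tag{5}$$

For $u\ge1$,

$$\sum_{s=0}^{u-1}\psi_{u-s}(a+s,b+s)=f_u(a,b)-f_{u+1}(a,b)+f_1(a+u,b+u).\tag{6}$$

Since $f_1\le0$, equation (6) gives $f_{u+1}(a,b)\le f_u(a,b)$. In particular, every $f_k$ is at most $0$. Also, deleting the last row and column of a contiguous minor cannot decrease it. Reversing the order of both rows and columns shows the same for the first row and column.

Summing (6) over $1\le u<\ell$ gives

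$$\sum_{k\ge1,\ s\ge0,\ k+s<\ell}\psi_k(a+s,b+s)\le-f_\ell(a,b).\tag{7}$$

Now put $\lambda=-\log(\det U\det L)$. For $0\le a,b\le r-k$, the deletion property gives

$$f_k(a,a+r)\ge\log\det U,\qquad f_k(b+r,b)\ge\log\det L.$$

Apply (5) with $a'=b+r$ and $b'=a+r$. Its left side is nonnegative and $f_k(a',b')\le0$, so

$$-\lambda\le f_k(a,b)\le0\qquad(0\le a,b\le r-k).\tag{8}$$

In other words, every contiguous minor of $P$ lies in $[2^{-\lambda},1]$.

Finally, sum the last inequality in (4) over $1\le k<r$ and $0\le a,b<r-k$. There are $(r-1)r(2r-1)/6$ such triples. By (5) and (8), the terms $\varphi$ contribute at most $2\lambda$ for each of the $r-1$ values of $k$. By (7) and (8), the terms $\psi$ contribute at most $\lambda$ for each of the $2r-3$ values of $b-a$. Hence

$$\frac{(r-1)r(2r-1)}3\le4(r-1)\lambda,$$

and so $\lambda\ge r^2/12$. ∎

**Corollary 6.2.** *Let $K$ be totally nonnegative with entries at most $1$. For any $i,j$, put $U=K[\le i,>j]$ and $L=K[>i,\le j]$. If $0<\eta\le1$ and $r\ge24\log(2N/\eta)$, then*

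$$\min\big(s_r(U),s_r(L)\big)\le\eta.$$

*Proof.* Suppose $s_r(U)>\eta$. By Cauchy–Binet, the squares of the $r\times r$ minors of $U$ sum to more than $\eta^{2r}$. There are at most $(2N)^{2r}$ such minors, so one exceeds $(\eta/2N)^r$.

If the same holds for $L$, the rows and columns of these two minors form a submatrix as in Lemma 6.1. The product of the two minors exceeds $(\eta/2N)^{2r}\ge2^{-r^2/12}$, a contradiction. ∎

### 6.2 Recovering the Blocks from Products

We first record a version of the randomized range finder [HMT11] that tolerates errors in the oracle.

**Lemma 6.3.** *Let $U$ have entries in $[0,1]$, and let $r=O(B)$. Given $\eta$-oracles for $U$ and $U^\top$, with $2^{-B}\le\eta\le1$, there is a routine* LowRank *that either rejects or returns a factored matrix $\hat U$ of inner dimension $O(B)$. Except with probability $O(2^{-B})$:*

1. *if $s_{r+1}(U)\le\eta$, it does not reject;*
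2. *if it does not reject, then $\|U-\hat U\|\le N^{O(1)}\eta$.*

*It makes $O(B)$ oracle calls and spends $B^{O(1)}$ additional time per row and column.*

*Proof.* Draw a matrix $\Omega$ of independent random signs with $p=C(r+B)$ columns, for a large constant $C$. Put $g=\sqrt{2Np}$, so that $\|\Omega\|\le g$. The oracle returns $U\Omega+E$ with $\|E\|\le\eta g$.

Let $Q$ be an orthonormal basis for the columns of this matrix. Compute $Q^\top U$ with the second oracle, and multiply by $Q$ to define $\hat U$, keeping the two factors separate. To find $Q$, run Gram–Schmidt exactly over the rationals, then normalize and round. There are only $O(B)$ columns, so the intermediate numbers have $B^{O(1)}$ bits.

Suppose $s_{r+1}(U)\le\eta$. Write $U=U_r+D$, where $U_r$ has rank at most $r$ and $\|D\|\le\eta$. Let $V$ be an orthonormal basis of the row space of $U_r$. The columns of $V^\top\Omega$ are independent, isotropic and subgaussian. By [Ver12, Theorem 5.39], its least singular value is at least $\sqrt p-C'\sqrt r-u$ with probability at least $1-2e^{-c'u^2}$, for absolute constants $C',c'>0$. It is therefore at least $1$, except with probability $2^{-B}$.

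On this event $U_r=U_r\Omega(V^\top\Omega)^+V^\top$. Also,

$$(\mathrm{Id}-QQ^\top)U_r\Omega=-(\mathrm{Id}-QQ^\top)(E+D\Omega).$$

It follows that $\|(\mathrm{Id}-QQ^\top)U_r\|\le2\eta g$. Including $D$, the second oracle's error, and rounding, we get $\|U-\hat U\|\le5\eta g$.

To decide whether to reject, draw $B$ fresh sign vectors $x$. Reject if, for any of them, the oracle's answer differs from $\hat Ux$ by more than $6\eta g\sqrt{2N}$. The preceding bound proves part 1.

For part 2, let $v$ be a top right singular vector of $U-\hat U$. Flipping the sign of $x$ at the largest coordinate of $v$ shows that $|v^\top x|\ge1/\sqrt{2N}$ with probability at least $1/2$. Thus an error exceeding $14N\eta g$ passes all the tests with probability at most $2^{-B}$. ∎

**Lemma 6.4.** *Let $K$ have dimensions at most $k$ and consist of blocks with disjoint row sets and disjoint column sets. Suppose each block is totally nonnegative with entries at most $1$. There is an absolute constant $C$ such that, given $\eta$-oracles for $K$ and $K^\top$ with $2^{-B}\le\eta\le N^{-C\log N}$, we can find $Y,W$ satisfying*

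$$\|K-YW^\top\|\le N^{C\log N}\eta,$$

*with $O(B\log N)$ nonzeros per row. This takes $B^{O(1)}$ oracle calls and $kB^{O(1)}$ additional time, and fails with probability at most $N^{O(1)}2^{-B}$.*

*Proof.* We proceed in rounds, handling all blocks simultaneously. Concatenating one unit vector for each block, a single oracle call supplies a product with every block, with error at most $\eta'=\sqrt{2N}\eta$. Padding with zeros and restricting the output gives products with any chosen submatrix of each block.

Put $r=\lceil24(B+\log2N)\rceil$. We always run LowRank with rank parameter $r+2$ and error $\eta'$.

Consider a block $H$ with $a$ rows and $b$ columns, and let $h=\lfloor(a+b)/2\rfloor$. For $\max(0,h-b)\le i\le\min(a,h)$, define

$$U_i=H[\le i,\,>h-i],\qquad L_i=H[>i,\,\le h-i].$$

At the smallest $i$ the matrix $U_i$ is empty, and we regard it as accepted. At the largest $i$ the matrix $L_i$ is empty. Binary search with LowRank finds an $i$ such that $U_i$ is accepted, and either $i$ is largest or $U_{i+1}$ is rejected. This search does not require acceptance to be monotone in $i$.

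If $U_{i+1}$ is rejected, then $s_r(U_{i+1})>\eta'$. Corollary 6.2 gives $s_r(L_{i+1})\le\eta'$. Since $L_i$ has just one additional row and one additional column, $s_{r+2}(L_i)\le\eta'$. So LowRank accepts $L_i$. In either case we obtain approximations to both $U_i$ and $L_i$ with error $N^{O(1)}\eta$.

Store these approximations and subtract them from the oracles. The results are $N^{O(1)}\eta$-oracles for the matrix in which each $H$ is replaced by the two blocks

$$H[\le i,\le h-i]\qquad\text{and}\qquad H[>i,>h-i].$$

This matrix again has the form in the lemma. In each new block, the number of rows plus columns is at most $\lceil(a+b)/2\rceil$.

After $O(\log N)$ rounds all blocks are empty. Each round multiplies the error by $N^{O(1)}$, and adds $O(B)$ stored coefficients per row and column. Concatenating the stored factors gives $Y$ and $W$. A call to any of the modified oracles costs one original call and $kB^{O(1)}$ time. A union bound over the uses of LowRank finishes the proof. ∎

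*Proof of Theorem 2.3.* Take $N$ to be the maximum of $k$, $\lceil\log(1/\epsilon)\rceil$ and a large constant. Apply Lemma 6.4 to a single block, with $B=\log(1/\epsilon)+O(\log^2N)$ and $\eta=2^{-B}$. ∎

*Proof of Lemma 5.1.* Repeatedly halve the list of terminals in the order $\prec$. Let $A_j$ be the block-diagonal part of $A$ on the intervals at depth $j$. Then $A_0=A$, and $A_j=0$ once all intervals are singletons. Moreover,

$$A_j-A_{j+1}=K_j-K_j^\top,$$

where $K_j$ consists of the blocks joining the first half of each interval to its second half. By Lemma 3.4, these blocks satisfy the hypothesis of Lemma 6.4 after their columns are reversed.

Let $\Pi_1$ and $\Pi_2$ be the coordinate projections onto the first and second halves. Then

$$K_j=\Pi_1A_j\Pi_2,\qquad K_j^\top=-\Pi_2A_j\Pi_1.$$

An oracle for $A_j$ therefore supplies both oracles needed by Lemma 6.4. Let $\hat K_j$ be its output. Subtracting $\hat K_j-\hat K_j^\top$ gives an oracle for $A_{j+1}$.

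There are $O(\log N)$ depths, and each multiplies the error by $N^{O(\log N)}$. Hence $\sum_j(\hat K_j-\hat K_j^\top)$ has error $2^{O(\log^3N)}\eta$, and its factors have $O(B\log^2N)$ nonzeros per row. The time and failure bounds add over the depths. ∎
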